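# Entire Ginzburg–Landau minimizers and stable harmonic cones up to dimension six

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $3\le N\le 6$ we prove that every nonconstant entire local minimizer $u:\mathbb R^N\to\mathbb R^N$ of the Ginzburg–Landau energy is the radial vortex, up to isometries. Nothing is assumed about energy growth, degree or behaviour at infinity. For $N=3$ this confirms a conjecture of Millot and Pisante. For $N=4,5,6$ the conclusion holds for every nonconstant solution of finite Morse index. The main ingredient is an extension of the Brezis–Coron–Lieb and Nakajima theorems to dimensions 5 and 6: up to orthogonal transformations, $x/|x|$ is the only nonconstant stable tangent map $\mathbb R^N\to S^{N-1}$. The classification of minimizers is false for $N\ge8$. The case $N=7$ remains open.

## 1. Introduction

We study entire solutions $u:\mathbb R^N\to\mathbb R^M$ of
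$$\Delta u+(1-|u|^2)u=0, \tag{1}$$
the Euler–Lagrange system of
$$E(u,\Omega)=\int_\Omega \tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2 .$$
Entire solutions satisfy $|u|\le1$, by the Keller–Osserman argument applied to $\Delta(|u|^2-1)\ge2|u|^2(|u|^2-1)$.

A solution is a *local minimizer* if it minimizes $E$ on every ball among maps with the same boundary values. It is *stable in* $\Omega$ if
$$\int|\nabla\xi|^2-(1-|u|^2)|\xi|^2+2(u\cdot\xi)^2\ge0\qquad\text{for all }\xi\in C_c^\infty(\Omega;\mathbb R^M).$$
Local minimizers are stable. Solutions of finite Morse index are stable outside a compact set.

For $M=N$ there is the vortex solution $U(x)=F(|x|)\,x/|x|$, where
$$F''+\tfrac{N-1}{r}F'-\tfrac{N-1}{r^2}F+(1-F^2)F=0,\qquad F(0)=0,\quad F(\infty)=1 .$$
The profile is increasing and $F'(0)>0$. At infinity, $1-F=O(r^{-2})$ and $rF'\to0$ (see [MP, P]). Brezis [B] asked whether $U$ is the only solution of degree $\pm1$, up to symmetries. This fails for general solutions when $N=8$ [F] and $N=6$ [GX]. We address the variational question: is $U$ the only nonconstant local minimizer?

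### Previous results

- For $N=2$ the answer is yes, by Sandier [S] and Mironescu [M]. Liu and Zhao [LZ] recently extended this to stable solutions with $|u|\to1$.
- For $N=3$, Millot and Pisante [MP] proved it under the hypothesis $\sup_R R^{-1}E(u,B_R)<\infty$. They conjectured that this hypothesis follows from minimality.
- For $N\ge4$, Pisante [P] proved that $U$ is a local minimizer. He also characterized it among solutions with $|u|\to1$, degree $\pm1$, and the same leading-order energy as $U$.
- For the related problem on a ball with boundary datum $x$, minimality of the radial solution was recently settled in [CLWY, IN].

In higher dimensions the obstacle is the classification of tangent maps $\mathbb R^N\to S^{N-1}$. Nonconstant minimizing tangent maps are orthogonal transforms of $x/|x|$ when $N=3$, by Brezis, Coron and Lieb [BCL]. Nakajima [N] proved the same for stable tangent maps when $N=4$. The works [SU, LW2, L1] exclude stable cones whose target sphere has larger dimension, and [L2] studies generic boundary data. To my knowledge, no classification was known for any $N\ge5$.

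### New results

**Theorem A.** *Let $3\le N\le6$ and $M\ge N$. Let $u:\mathbb R^N\to\mathbb R^M$ be a nonconstant solution of (1). Assume that either*

1. *$u$ is a local minimizer, or*
2. *$M\ge4$ and $u$ is stable outside a compact set.*

*Then $M=N$, and $u(x)=QU(x-x_0)$ for some $Q\in O(N)$ and $x_0\in\mathbb R^N$.*

Thus for $N=M\in\{4,5,6\}$, every other nonconstant entire solution has infinite Morse index.

A weakly harmonic map $\Phi$ into a sphere is *stable* if $\int|\nabla X|^2-|\nabla\Phi|^2|X|^2\ge0$ for all compactly supported $X\in H^1\cap L^\infty$ with $X\cdot\Phi=0$.

**Theorem B.** *Let $2\le n\le5$ and $k\ge\max(n,3)$. Let $\phi:S^n\to S^k$ be a smooth nonconstant harmonic map such that $\phi(x/|x|)$ is stable. Then $k=n$ and $\phi\in O(n+1)$.*

The new cases are $n=k=4$ and $n=k=5$. The proof also recovers the case $n=k=3$ [N] and the cases $k>n$ [SU, LW2, L1].

**Corollary C.** *Let $N\in\{5,6\}$ and let $\Omega\subset\mathbb R^N$ be open. Let $\Phi:\Omega\to S^{N-1}$ be a stable stationary harmonic map, for instance an energy minimizer. Then every tangent map at a singular point is $Qx/|x|$ with $Q\in O(N)$. In particular, every singularity has degree $\pm1$.*

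The Millot–Pisante conjecture is the case $N=M=3$ of the next result.

**Theorem D.** *For all $N,M\ge3$, every entire local minimizer satisfies $E(u,B_R)\le C(N,M)R^{N-2}$ for all $R>0$.*

Theorem A is false whenever $N,M\ge7$ and $(N,M)\neq(7,7)$; see Section 5. I do not settle the case $N=M=7$, nor the case of merely stable solutions when $N=M=3$.

**Method.** The proof of Theorem B uses the conformal and Killing test fields, and the spherical harmonic expansion, that X. Li [L1] used for $k>n$. There are two new steps. First, we optimize the stability inequality separately in each direction. The resulting inequalities are equalities for the identity, and they settle $n=k=4$. Second, for $n=k=5$ one direction may degenerate. We exclude this with a weighted test field, using the stress-energy identity to evaluate the weighted energy exactly.

## 2. Proof of Theorem B

In this section, integrals are taken over $S^n$ with respect to the uniform probability measure. Put
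$$e=|\nabla\phi|^2,\qquad \kappa=\frac{(n-1)^2}{4},\qquad \beta=\kappa-(n-2)=\frac{(n-3)^2}{4}.$$
The harmonic map equation is $-\Delta\phi=e\phi$.

Test the stability of the cone with $\eta(|x|)V(x/|x|)$. Since $\kappa$ is the sharp Hardy constant in $\mathbb R^{n+1}$, we obtain, as in [SU],
$$\mathcal Q(V):=\int|\nabla V|^2+(\kappa-e)|V|^2\ge0\qquad\text{for all smooth }V\perp\phi. \tag{2}$$
We also write $\mathcal Q$ for the associated bilinear form.

### 2.1. Identities

Let $\mathbf e_i$ be the standard basis of $\mathbb R^{k+1}$, and set
$$P_i=\mathbf e_i-\phi_i\phi\quad(i\le k+1),\qquad W_i=d\phi(\nabla x_i)\quad(i\le n+1).$$
For every skew matrix $S$ and every $V\perp\phi$,
$$\mathcal Q(S\phi,V)=\kappa\int S\phi\cdot V,\qquad \mathcal Q(W_i,V)=\beta\int W_i\cdot V. \tag{3}$$
The first identity follows directly from the equation. For the second, note that $\partial_i[\phi(x/|x|)]=W_i/|x|$. Differentiating the equation of the cone shows that $-\Delta W_i-eW_i+(n-2)W_i$ is parallel to $\phi$. If $n\ge3$, then $\kappa\neq\beta$, so (3) gives $\mathcal Q(S\phi,W_i)=0$.

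We have $|P_i|^2=1-\phi_i^2$, $|\nabla P_i|^2=|\nabla\phi_i|^2+e\phi_i^2$ and $\int e\phi_i^2=\int|\nabla\phi_i|^2$. Hence
$$\mathcal Q(P_i)=3\int|\nabla\phi_i|^2-\int e+\kappa\Big(1-\int\phi_i^2\Big), \tag{4}$$
and, for every smooth function $f$,
$$\sum_i\mathcal Q(fP_i)=\int k|\nabla f|^2+k\kappa f^2-(k-2)ef^2 . \tag{5}$$

The stress-energy tensor of $\phi$ is divergence free. Test it with the vector field $x_i\nabla x_i$, whose covariant derivative is $\nabla x_i\otimes\nabla x_i-x_i^2\,\mathrm{Id}$. This gives
$$(n-1)\int e\,x_i^2=\int e-2\int|W_i|^2 . \tag{6}$$

Given $f$, put
$$a=\int f\phi,\qquad K_i=(a\cdot\phi)\mathbf e_i-\phi_i a,\qquad J_i=\int f\,\nabla x_i\cdot\nabla\phi_i .$$
The field $K_i$ has the form $S\phi$ with $S$ skew. It satisfies $|K_i|^2\le|a|^2-a_i^2=\int fP_i\cdot K_i$. Also $J_i=\int fP_i\cdot W_i$. Applying (2) and (3) to $fP_i-K_i-tW_i$ yields
$$0\le\mathcal Q(fP_i)-\kappa(|a|^2-a_i^2)-2\beta tJ_i+\beta t^2\int|W_i|^2 . \tag{7}$$
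This holds for all real $t$. When $n=2$ or $i>n+1$, we omit the terms containing $t$.

### 2.2. One inequality for each direction

Let $c=\int\phi$, $\nu=1-|c|^2>0$ and $\tau=|c|^2/\nu$, so that $1/\nu=1+\tau$. Write
$$\phi=c+\sqrt\nu\,(\ell+\psi),$$
where $\ell$ is linear and $\psi$ contains only spherical harmonics of degree at least 2.

By the singular value decomposition, after orthogonal changes of variables in the domain and the target,
$$\ell_i=\sqrt{(n+1)p_i}\;x_i\quad(i\le n+1),\qquad \ell_i=0\quad(i>n+1),$$
with $p_i\ge0$. Put $p_i=0$ for $i>n+1$. Define
$$\delta_i=\int\psi_i^2,\qquad \varepsilon_i=\int|\nabla\psi_i|^2-n\psi_i^2,\qquad G_i=\frac1\nu\int|W_i|^2,$$
and let $\delta=\sum\delta_i$ and $\varepsilon=\sum\varepsilon_i$. Then
$$\varepsilon_i\ge(n+2)\delta_i,\qquad \sum p_i+\delta=1,\qquad \sum_{i\le n+1}G_i=\frac1\nu\int e=n+\varepsilon .$$

**If $k=n$, it suffices to prove $\varepsilon=0$.** Indeed, in that case $\phi=c+\sqrt\nu\,\ell$. The even part of the identity $|\phi|^2=1$ shows that $\ell$ is orthogonal. The odd part then gives $c=0$.

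Introduce
$$\alpha=3n-\kappa,\qquad T=n-\kappa+\varepsilon,\qquad b_i=3\varepsilon_i+\alpha\delta_i\ge0,$$
$$r_i=T-b_i,\qquad A_i=\alpha p_i-r_i .$$
Take $f=1$ in (7). By (4), the terms without $t$ add up to $\nu A_i$. Therefore
$$A_i\ge0,\qquad A:=\sum_{i\le k+1}A_i=k\kappa-(k-2)(n+\varepsilon). \tag{8}$$
If $n\le4$ and $k>n$, the last expression is negative, a contradiction. If $n=k=3$, it equals $-\varepsilon$, so $\varepsilon=0$.

From now on $n\in\{4,5\}$. For $f=1$ we have $J_i^2=n^2\nu p_i/(n+1)$. The discriminant condition in (7) gives, for $i\le n+1$,
$$A_iG_i\ge g\,\alpha p_i,\qquad g:=(1+\tau)\gamma,\qquad \gamma:=\frac{\beta n^2}{(n+1)\alpha}. \tag{9}$$

Call an index $i$ *good* if $r_i>0$. A good index has $\alpha p_i=A_i+r_i>0$, so $i\le n+1$. By (9), it has $A_i>0$ and
$$G_i\ge g\Big(1+\frac{r_i}{A_i}\Big)>g .$$
Suppose that there are $m\ge1$ good indices. Then $A>0$. Summing over them and using Cauchy–Schwarz gives
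$$n+\varepsilon\ \ge\ (1+\tau)\gamma\Big[m+\frac1A\Big(\sum_{\rm good}\sqrt{r_i}\Big)^2\Big]. \tag{10}$$
Since $r_i\le T$, we also have
$$m\ge\frac1T\sum_{\rm all}r_i,\qquad \sum_{\rm good}\sqrt{r_i}\ge\frac1{\sqrt T}\sum_{\rm all}r_i . \tag{11}$$

### 2.3. The case $n=k=4$

Here $\alpha=\frac{39}4$, $\gamma=\frac{16}{195}$, $T=\frac74+\varepsilon$ and $A=1-2\varepsilon$. Since $\sum b_i\le(3+\frac{39}{24})\varepsilon\le5\varepsilon$, we have $\sum r_i\ge\frac{35}4$. So good indices exist, and $\varepsilon<\frac12$. By (10) and (11),
$$(4+\varepsilon)\Big(\frac74+\varepsilon\Big)\ge\frac{28}{39}\Big(1+\frac{35}{4(1-2\varepsilon)}\Big)\ge7+\frac{490}{39}\varepsilon .$$
The left side is at most $7+\frac{25}4\varepsilon$. Hence $\varepsilon=0$.

### 2.4. The case $n=5$: first reductions

Now $\kappa=4$, $\beta=1$, $\alpha=11$, $\gamma=\frac{25}{66}$ and $T=1+\varepsilon$.

Let $\delta_i^o$ be the squared $L^2$ norm of the odd part of $\psi_i$ under $x\mapsto-x$, and let $\delta^o=\sum\delta_i^o$. Harmonics of degrees 2 and 3 have eigenvalues 12 and 21. So $\varepsilon\ge7\delta+9\delta^o$, and
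$$\sum b_i=3\varepsilon+11\delta\le\tfrac{32}7\varepsilon-14\delta^o. \tag{12}$$

Suppose $k\ge6$. Then $\sum r_i\ge7$ and $0<A\le4(1-\varepsilon)$. Thus $T<2$ and $AT\le4$, and (11) gives $m\ge4$. Now (10) yields
$$6>5+\varepsilon\ge\tfrac{25}{66}\big(4+\tfrac{49}4\big)>6,$$
a contradiction.

So $k=5$. Then $\sum r_i\ge6+\frac{10}7\varepsilon$ and $A=5-3\varepsilon>0$. We have $AT\le\frac{16}3$ and $(\sum r_i)^2\ge\frac{36}5(5+\varepsilon)$. Inserting these in (10) and (11) gives $1\ge\frac{45}{88}(1+\tau)$. We record
$$T<\tfrac83,\qquad \tau<1. \tag{13}$$

Relabel the coordinates so that $r_6=\min_i r_i$. We distinguish two cases.

### 2.5. The case $r_6\ge T/100$

All six indices are good, so (10) gives
$$T\Big(\sum\sqrt{r_i}\Big)^2\le(1+\varepsilon)(7.2+2.64\varepsilon)(5-3\varepsilon)=36+27.6\varepsilon-16.32\varepsilon^2-7.92\varepsilon^3. \tag{14}$$
Put $s=\sqrt{r_6/T}$. Then
$$1-\sqrt{r_i/T}=\frac{b_i/T}{1+\sqrt{r_i/T}}\le\frac{b_i}{T(1+s)} .$$
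Summing and using (12), we get
$$\sqrt T\sum\sqrt{r_i}\ge6+\Big(6-\frac{32}{7(1+s)}\Big)\varepsilon. \tag{15}$$

Suppose $\varepsilon>0.26$. Since $s\ge0.1$, the right side of (15) is at least $6+1.84\varepsilon$. Then (14) gives $5.52\ge19.7\varepsilon+7.92\varepsilon^2>5.6$, which is false.

Thus $\varepsilon\le0.26$. By (12), $s^2\ge1-\frac{32\varepsilon}{7T}\ge\frac{25}{441}$. So the right side of (15) is at least $6+2.3\varepsilon$. Now (14) gives $(6+2.3\varepsilon)^2\le36+27.6\varepsilon$. Hence $\varepsilon=0$, as required.

### 2.6. The case $r_6<T/100$ is impossible

Let $I$ be the set of good indices $i\le5$, and let $j=|I|$. Since $b_6>0.99T$, inequality (12) gives
$$jT\ge\sum_{i\in I}r_i\ge5.99T-\tfrac{32}7(T-1)+14\delta^o\ge1.418\,T+4.571+14\delta^o. \tag{16}$$
Because $T<\frac83$, only two possibilities remain:
$$j=5\ \text{ and }\ T\ge1.276,\qquad\text{or}\qquad j=4\ \text{ and }\ T\ge1.77. \tag{17}$$

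**Step 1: the weighted inequality.** Put $y=x_6^2$ and $f=\sqrt{1+y}$. The first five moments of $y$ are $\frac16,\frac1{16},\frac1{32},\frac7{384},\frac3{256}$. Using $\frac1{1+y}\le1-y+y^2-\frac12y^3$ on $[0,1]$, we find
$$\int|\nabla f|^2=\int\frac{y(1-y)}{1+y}\le\frac16-\frac18+\frac1{16}-\frac7{256}+\frac3{512}<\frac1{12}.$$
Hence $\int5|\nabla f|^2+20f^2\le23.75$. By (6),
$$\frac3\nu\int ef^2=\frac{15}4(5+\varepsilon)-\frac32G_6=9+\frac94T+\frac32\sum_{i\le5}G_i .$$
Sum (7) over all six indices, with $t=J_i/(\nu G_i)$ for $i\in I$ and $t=0$ otherwise. Using (5) and dividing by $\nu$, we obtain
$$\frac{23.75-20|a|^2}{\nu}\ \ge\ 9+\frac94T+\sum_{i\in I}\Big[\frac32G_i+\frac{1+\tau}{G_i}\cdot\frac{J_i^2}{\nu}\Big]. \tag{18}$$

**Step 2: the left side of (18).** Let $\bar f=\int f$. Since $f$ is a $\frac12$-Lipschitz function of $y$,
$$\operatorname{Var}f\le\tfrac14\operatorname{Var}y=\tfrac5{576},\qquad \tfrac76-\tfrac5{576}\le\bar f^{\,2}\le\tfrac76 .$$
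As $f$ is even, $a=\bar fc+\sqrt\nu\int(f-\bar f)\psi$. It follows that
$$\frac{20|a|^2}{\nu}\ge20\bar f^{\,2}\tau-40\bar f\sqrt{\tau\delta\operatorname{Var}f}\ge23.15\,\tau-4.03\sqrt{\tau\delta}.$$
Moreover $4.03\sqrt{\tau\delta}\le4.9\tau+0.84\delta$ and $0.84\delta\le0.12\varepsilon$. So the left side of (18) is at most
$$23.75+5.5\,\tau+0.12\,(T-1). \tag{19}$$

**Step 3: a lower bound for $J_i^2$.** For $i\le5$, integration by parts gives
$$J_i=\int\phi_i\,x_i\,H(y),\qquad H(y)=6(1+y)^{1/2}-(1+y)^{-1/2}.$$
On $[0,1]$ we have $0\le H'\le\frac72$ and $H\ge5+\frac72y-\frac98y^2$.

Under the probability density $6x_i^2$, the variable $y$ has mean $\frac18$, second moment $\frac3{80}$ and variance $\frac7{320}$. Under this density $H$ therefore has mean $\bar H\ge5.395$ and variance at most $\frac{49}4\cdot\frac7{320}<0.268$.

The function $x_iH$ is odd, and $\psi_i$ is orthogonal to $x_i$. Hence
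$$\sqrt{6/\nu}\;J_i=\bar H\sqrt{p_i}+\zeta_i,\qquad \zeta_i=\sqrt6\int\psi_i\,x_i(H-\bar H),\qquad \zeta_i^2\le0.268\,\delta_i^o .$$
The elementary inequality $(X+Y)^2\ge0.99X^2-99Y^2$ now gives
$$J_i^2/\nu\ge4.8\,p_i-4.5\,\delta_i^o .$$

**Step 4: the right side of (18).** Let $i\in I$. We know that $G_i>g=\frac{25}{66}(1+\tau)$. Inequality (9) can be rewritten as $11p_i/G_i\ge r_i/(G_i-g)$. So the bracket in (18) is at least
$$\frac32g+\frac32(G_i-g)+\frac{4.8}{11}\cdot\frac{(1+\tau)r_i}{G_i-g}-12\delta_i^o .$$
By the arithmetic–geometric mean inequality, this is at least
$$0.568(1+\tau)+1.618\sqrt{(1+\tau)r_i}-12\delta_i^o .$$

Set $L(T)=1.418\sqrt T+4.571/\sqrt T$, and note that $L>5$. By (16),
$$\sum_{i\in I}\sqrt{r_i}\ge L(T)+14\delta^o/\sqrt T .$$
By (13), $1.618\cdot14/\sqrt T>12$, so the terms containing $\delta^o$ have nonnegative sum. Also $\sqrt{1+\tau}\ge1+0.41\tau$ and $j\ge4$. Since $0.568\cdot4+1.618\cdot5\cdot0.41>5.5$, the right side of (18) is at least
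$$9+2.25\,T+0.568\,j+1.618\,L(T)+5.5\,\tau. \tag{20}$$

**Step 5: conclusion.** Comparing (19) and (20) gives
$$2.13\,T+1.618\,L(T)+0.568\,j\le14.63 .$$
The derivative of the left side in $T$ is $2.13+0.809\,T^{-1/2}(1.418-4.571/T)$, which is positive for $T\ge1.276$. At $(j,T)=(5,1.276)$ the left side exceeds $14.69$. At $(j,T)=(4,1.77)$ it exceeds $14.65$. Both alternatives in (17) are therefore impossible. This proves Theorem B. ∎

### 2.7. Cones not assumed to be smooth

We use the following theorem of Lin and Wang [LW2]. The singular set of a stable stationary harmonic map from a domain in $\mathbb R^N$ to $S^k$ has Hausdorff dimension at most $N-k-1$ if $3\le k\le5$, and at most $N-6$ if $k\ge6$.

**Lemma 1.** *Let $3\le N\le6$ and $M\ge\max(N,4)$. Let $\Phi:\mathbb R^N\to S^{M-1}$ be a nonconstant, $0$-homogeneous, stable stationary harmonic map. Then $M=N$ and $\Phi=Qx/|x|$ with $Q\in O(N)$.*

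*Proof.* The singular set is a cone of dimension at most zero, so it is contained in $\{0\}$. Apply Theorem B to $\Phi|_{S^{N-1}}$. ∎

*Proof of Corollary C.* Stable stationary harmonic maps into $S^k$, $k\ge3$, with bounded energy form a strongly compact class in $H^1_{\rm loc}$ [HW]. So every tangent map at a singular point satisfies the hypotheses of Lemma 1. By small-energy regularity [E], the blow-ups converge smoothly away from the origin. The singular point is therefore isolated and has degree $\pm1$. ∎

## 3. Proof of Theorem D

We adapt the averaging argument of Hardt, Kinderlehrer and Lin [HKL], adding a boundary layer to handle the potential. Constants depend only on $N$ and $M$. Write $E(R)=E(u,B_R)$ and let $R\ge2$.

Let $h$ be the harmonic extension of $u|_{\partial B_R}$ to $B_R$. Then $|h|\le1$. Expanding in spherical harmonics and using Cauchy–Schwarz,
$$D:=\int_{B_R}|\nabla h|^2\le\|u\|_{L^2(\partial B_R)}\|\nabla u\|_{L^2(\partial B_R)}\le CR^{(N-1)/2}E'(R)^{1/2}.$$

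For $a,y\in\mathbb R^M$ with $|a|<\frac12$, $|y|\le1$ and $y\ne a$, let $\pi_a(y)$ be the point where the ray from $a$ through $y$ meets $S^{M-1}$. Then
$$|\nabla\pi_a(y)|\le\frac C{|y-a|},\qquad|\pi_a(y)-y|\le3(1-|y|).$$
Since $M\ge3$, we have $\int_{|a|<1/2}|y-a|^{-2}\,da\le C$. By Fubini's and Sard's theorems, there is a regular value $a$ of $h$ such that $v=\pi_a\circ h$ satisfies $\int_{B_R}|\nabla v|^2\le CD$. The set $h^{-1}(a)$ is empty or a submanifold of codimension $M$, so $v\in H^1(B_R;S^{M-1})$.

Put $\chi=\min(1,R-|x|)$ and $\tilde u=h+\chi(v-h)$. This map equals $u$ on $\partial B_R$ and has modulus one in $B_{R-1}$. In the remaining shell, $0\le1-|\tilde u|\le3(1-|h|)$. By minimality,
$$E(R)\le CD+C\int_{B_R\setminus B_{R-1}}(1-|h|)^2\le CD+C\int_{\partial B_R}(1-|u|)^2 .$$
The second inequality follows by integrating along radii.

The last integral is bounded both by $4E'(R)$ and by $CR^{N-1}$, hence by their geometric mean. Therefore
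$$E(R)^2\le CR^{N-1}E'(R)\qquad(R\ge2).$$
If $E(R)>0$, integrating $(-1/E)'\ge C^{-1}r^{1-N}$ over $[R,\infty)$ gives $E(R)\le CR^{N-2}$. For $R<2$, the bound follows from the standard monotonicity formula
$$\frac{d}{dr}\big(r^{2-N}E(r)\big)=r^{2-N}\int_{\partial B_r}|\partial_ru|^2+\frac12r^{1-N}\int_{B_r}(1-|u|^2)^2. \tag{21}$$
This proves Theorem D. ∎

## 4. Proof of Theorem A

The main theorem of [MP] states that a nonconstant local minimizer $\mathbb R^3\to\mathbb R^3$ with $\sup_R R^{-1}E(u,B_R)<\infty$ equals $QU(\cdot-x_0)$. Together with Theorem D, this settles $N=M=3$.

In all other cases, $M\ge4$ and $u$ is stable outside a compact set. Put $w=1-|u|^2\in[0,1]$.

### 4.1. Stability controls the energy

**Lemma 2.** *If $M\ge4$ and $u$ is stable in $\Omega$, then for all $\varphi\in C_c^\infty(\Omega)$,*
$$\int\varphi^2\big(|\nabla u|^2+3w^2\big)\le\big(M+\tfrac92\big)\int|\nabla\varphi|^2 .$$

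*Proof.* Let $\mathcal L=-\Delta-w+2u\otimes u$ and $X_i=\mathbf e_i-u_iu$. Using (1), one computes
$$\sum_i|X_i|^2=M-1+w^2,\qquad\sum_iX_i\cdot\mathcal LX_i=2|\nabla u|^2-\tfrac12|\nabla w|^2-(M-1)w-w^3 .$$
The second variation in the direction $\varphi X_i$ is $\int|\nabla\varphi|^2|X_i|^2+\varphi^2X_i\cdot\mathcal LX_i$. Summing over $i$ and using $M-1\ge3$ gives
$$\int\varphi^2\big(3w+\tfrac12|\nabla w|^2-2|\nabla u|^2\big)\le M\int|\nabla\varphi|^2 .$$
Equation (1) also gives $w=|\nabla u|^2+w^2+\frac12\Delta w$. Substitute this in the term $3w$ and integrate by parts. The claim follows from $3|\varphi\nabla\varphi\cdot\nabla w|\le\frac12\varphi^2|\nabla w|^2+\frac92|\nabla\varphi|^2$. ∎

### 4.2. The blow-down

Applying Lemma 2 on dyadic annuli gives $E(u,B_R)=O(R^{N-2})$. By (21), $R^{2-N}E(u,B_R)$ increases to a limit $\Theta\in(0,\infty)$. Formula (21) also gives
$$R^{2-N}\int_{B_R}w^2\to0,\qquad\int_{|x|>R}|x|^{2-N}|\partial_ru|^2\to0\qquad(R\to\infty). \tag{22}$$

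Choose $R_l\to\infty$ such that $u_l=u(R_l\,\cdot)$ converges weakly in $H^1_{\rm loc}$ and almost everywhere to a map $\Phi$. We may also assume that
$$\Big(\tfrac12|\nabla u_l|^2+\tfrac14R_l^2(1-|u_l|^2)^2\Big)dx\rightharpoonup\mu$$
as Radon measures. By (22), the potential term tends to zero in $L^1_{\rm loc}$, and $\Phi$ is $0$-homogeneous with values in $S^{M-1}$.

**Strong convergence.** We use the standard consequence of small-energy regularity [CS, LW1]. There is $\eta_0>0$ such that $u_l\to\Phi$ locally uniformly, and strongly in $H^1_{\rm loc}$, outside the closed set
$$\Sigma=\{x:\ \mu(\overline B_r(x))\ge\eta_0r^{N-2}\text{ for all }0<r<1\}.$$
This set has locally finite $\mathcal H^{N-2}$ measure, and hence zero $2$-capacity.

We now follow the capacity argument of Hong and Wang [HW]; see also [KS]. Lemma 2 is scale invariant, so
$$\int\varphi^2\,d\mu\le C\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^N\setminus\{0\}).$$
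Thus $\mu(\Sigma\setminus\{0\})=0$. Also $\mu(\{0\})=0$, because $\mu(B_r)\le\Theta r^{N-2}$. Hence $\mu=\frac12|\nabla\Phi|^2dx$, and $u_l\to\Phi$ strongly in $H^1_{\rm loc}(\mathbb R^N)$. In particular $\frac12\int_{B_1}|\nabla\Phi|^2=\Theta$, so $\Phi$ is nonconstant.

**The limit is stationary and stable.** Pass to the limit in $\operatorname{div}(u_l\wedge\nabla u_l)=0$ and in the stress-energy identity for $u_l$. This shows that $\Phi$ is a stationary harmonic map.

Let $S$ be a smooth field of skew matrices with compact support in $\mathbb R^N\setminus\{0\}$. Since $u_l\cdot Su_l=0$, stability and the equation give, for large $l$,
$$0\le\int|\nabla(Su_l)|^2-R_l^2(1-|u_l|^2)|Su_l|^2=\int|\nabla(Su_l)|^2-\nabla u_l\cdot\nabla(S^{\mathsf T}Su_l).$$
By strong convergence and the harmonic map equation,
$$\int|\nabla(S\Phi)|^2-|\nabla\Phi|^2|S\Phi|^2\ge0 .$$
Cutting off near the origin and mollifying extends this to all compactly supported skew fields $S\in H^1\cap L^\infty$. Every admissible $X\perp\Phi$ equals $S\Phi$ with $S=X\otimes\Phi-\Phi\otimes X$. So $\Phi$ is stable.

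By Lemma 1, $M=N$ and $\Phi=Qx/|x|$. It follows that $\Sigma\subset\{0\}$, so $u_l\to\Phi$ uniformly on the unit sphere. By degree theory, $u$ has a zero.

Translate this zero to the origin. The hypotheses are translation invariant, so we may repeat the blow-down and assume from now on that $u(0)=0$.

### 4.3. From infinity to the core

We use Mironescu's division method [M], as in [MP, P]. For $r=e^t$ and $\omega\in S^{N-1}$, set $v(t,\omega)=u(r\omega)/F(r)$. Then
$$v_{tt}+\Big(N-2+\frac{2rF'}F\Big)v_t+\Delta_\omega v+(N-1)v+r^2F^2(1-|v|^2)v=0 .$$
Define
$$\mathcal P(t)=\int_{S^{N-1}}\frac12|\nabla_\omega v|^2-\frac{N-1}2|v|^2-\frac12|v_t|^2+\frac{r^2F^2}4(1-|v|^2)^2 .$$
Differentiating and using the equation,
$$\mathcal P'(t)=\int_{S^{N-1}}\Big(N-2+\frac{2rF'}F\Big)|v_t|^2+\frac{(r^2F^2)_t}4(1-|v|^2)^2\ge0. \tag{23}$$

As $t\to-\infty$, we have $v_t\to0$ uniformly and $v\to B\omega$ in $C^1(S^{N-1})$, where $B=\nabla u(0)/F'(0)$. Linear functions are eigenfunctions of $-\Delta_\omega$ with eigenvalue $N-1$. Hence $\mathcal P(-\infty)=0$.

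On $[0,1]\times S^{N-1}$, the maps $v(\log R_l+t,\omega)$ converge to $Q\omega$ in $H^1$. This follows from the strong convergence of $u_l$, together with $F\to1$ and $rF'\to0$. Moreover $F^2(1-|v|^2)=w-(1-F^2)$. By (22) and $1-F=O(r^{-2})$, the last term of $\mathcal P$ tends to zero in $L^1$ on these cylinders. So the average of $\mathcal P$ over $[\log R_l,\log R_l+1]$ tends to zero.

Since $\mathcal P$ is nondecreasing, it vanishes identically. By (23), $v_t=0$, and therefore $v=Q\omega$. This means $u=QU$. ∎

## 5. Failure in high dimensions

The following observation goes back to [INSZ]. Let $N,M\ge7$, and let $U_7$ be the vortex in $\mathbb R^7$, with profile $F$. Set
$$u(y,z)=(U_7(y),0)\in\mathbb R^7\times\mathbb R^{M-7},\qquad(y,z)\in\mathbb R^7\times\mathbb R^{N-7}.$$
On $\mathbb R^7\setminus\{0\}$, the positive function $\Psi=F/r^2$ satisfies
$$-\Delta\Psi-(1-F^2)\Psi=4F'/r^3\ge0 .$$
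So $-\Delta-(1-|u|^2)$ is a nonnegative operator. For $\xi$ supported in a ball $B$,
$$E(u+\xi,B)-E(u,B)=\frac12\int\Big(|\nabla\xi|^2-(1-|u|^2)|\xi|^2\Big)+\frac14\int\big(2u\cdot\xi+|\xi|^2\big)^2\ge0 .$$
Thus $u$ is a nonconstant local minimizer. It violates the conclusion of Theorem A unless $N=M=7$.

The restriction $N\le6$ in Theorem A, as stated for all $M\ge N$, is therefore sharp. For $M=N\ge2$, the vortex is the only nonconstant local minimizer when $N\le6$, and it is not the only one when $N\ge8$.
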